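\documentclass[letterpaper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Ksf}{\mathsf{K}}
\newcommand{\Nsf}{\mathsf{N}}
\newcommand{\Wsf}{\mathsf{W}}
\newcommand{\msf}{\mathsf{m}}
\newcommand{\Fc}{\mathcal{F}}
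\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ba}{\backslash}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[The singularity conjecture without property (T)]{The singularity conjecture for infinite covolume discrete subgroups and for real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
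We study the stationary measure on the Furstenberg boundary for a random walk on a Zariski dense discrete subgroup of an arbitrary semisimple Lie group. If the subgroup has infinite covolume and the step distribution has finite entropy, we prove that this measure is singular to Lebesgue measure. If the locally symmetric space has positive bottom of the spectrum, we prove the same for every step distribution, which extends the theorem of Kim--Zimmer for groups with property (T). Finally, we prove the singularity conjecture for all Zariski dense discrete subgroups of $\mathsf{SO}^\circ(n,1)$, $n \ge 2$, including all lattices.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Gsf$ denotes a connected semisimple Lie group which has finite center and no compact factor. We write $X$ for its symmetric space and $\Fc = \Gsf/\Psf$ for its Furstenberg boundary. We consider a probability measure $\msf$ such that the group $\Ga < \Gsf$ generated by $\supp \msf$ is discrete and Zariski dense. Exactly one probability measure $\nu$ on $\Fc$ is \emph{$\msf$-stationary}, i.e. satisfies $\nu = \sum_{\ga} \msf(\ga) \ga_* \nu$ \cite{GR, GM}. The following problem goes back to Kaimanovich--Le Prince \cite{KP}; we use the formulation of \cite{KZ}.

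\begin{conjecture}[Singularity conjecture] \label{conj}
For finitely supported $\msf$, the measure $\nu$ and the Lebesgue measure on $\Fc$ are mutually singular.
\end{conjecture}

Kim--Zimmer \cite{KZ} proved this for subgroups of infinite covolume when $\Gsf$ has property (T) or has rank one. Our first result settles the infinite covolume case for \emph{every} $\Gsf$. It only needs the \emph{entropy}
$$
H(\msf) := - \sum_{\ga \in \Ga} \msf(\ga) \log \msf(\ga)
$$
to be finite. Since orbits of $\Ga$ grow at most exponentially, this is weaker than having a \emph{finite first moment}, i.e. $\sum_{\ga} \msf(\ga) \dist_X(o, \ga o) < +\infty$ for $o \in X$.

\begin{theorem} \label{thm:main}
Let $\msf$ be a probability measure whose support generates (as a group) a Zariski dense discrete subgroup $\Ga < \Gsf$. If
$$
\Vol(\Ga \ba \Gsf) = + \infty \quad \text{and} \quad H(\msf) < + \infty,
$$
then $\nu$ is singular to the Lebesgue measure on $\Fc$.
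\end{theorem}

Step distributions of infinite entropy are treated in Theorem~\ref{thm:gap}, and real hyperbolic lattices in Theorem~\ref{thm:hyperbolic}.

\begin{remark} \label{rmk:intro} \
\begin{enumerate}
\item For subgroups of infinite covolume, singularity was known for all $\msf$ when $\Gsf$ has property (T) \cite[Theorem 1.2]{KZ}, and for $\msf$ with finite first moment when $\rank \Gsf = 1$ \cite[Theorem 1.5]{KZ}. The first of these results was found independently by Lee--Tiozzo--Van Limbeek \cite{LTV} for symmetric $\msf$. To our knowledge, Theorem~\ref{thm:main} is new already for finitely supported measures on $\mathsf{SL}(2,\Rb) \times \mathsf{SL}(2,\Rb)$.
\item The entropy hypothesis cannot be dropped. A $\mathbb{Z}$-cover of a closed hyperbolic surface is recurrent, so by Lyons--Sullivan \cite{LS} its fundamental group carries a measure $\msf$ for which $\nu$ is the Lebesgue measure.
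\item Discretization produces, on any lattice, a measure of finite first moment for which $\nu$ is absolutely continuous (see \cite{F71, BL, Derimay}). By Theorem~\ref{thm:main}, this property characterizes lattices among Zariski dense discrete subgroups.
\end{enumerate}
\end{remark}

The proofs in \cite{KZ, LTV} for groups with property (T) rest on a uniform decay of matrix coefficients of $L^2(\Ga \ba \Gsf)$, which fails in general. We use instead a maximal inequality, valid for all discrete subgroups, which bounds the probability that a random Weyl chamber comes close to $\Ga o$ inside a prescribed box (Section~\ref{sec:return}). If $\nu$ is absolutely continuous, this bound and the law of large numbers force the heat kernel of $\Ga \ba X$ to decay more slowly than any power of time. A study of the thick part (Section~\ref{sec:thick}) shows that this is incompatible with infinite volume.

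\subsection{Arbitrary step distributions}

Let $\lambda_0(\Ga \ba X) \ge 0$ be the bottom of the spectrum of the Laplacian on $L^2(\Ga \ba X)$. The next theorem makes \emph{no assumption} on the entropy, moments, or symmetry of $\msf$.

\begin{theorem} \label{thm:gap}
Let $\msf$ be a probability measure whose support generates (as a group) a Zariski dense discrete subgroup $\Ga < \Gsf$. If $\lambda_0(\Ga \ba X) > 0$, then $\nu$ is singular to the Lebesgue measure on $\Fc$.
\end{theorem}

In particular, for irreducible subgroups a single factor with property (T) suffices.

\begin{corollary} \label{cor:T}
Let $\msf$ be a probability measure whose support generates (as a group) a Zariski dense discrete subgroup $\Ga < \Gsf$ of infinite covolume. Let $\Gsf_T$ be the product of the simple factors of $\Gsf$ with property \emph{(T)}. If $\Ga \Gsf_T$ is dense in $\Gsf$, then $\nu$ is singular to the Lebesgue measure on $\Fc$.
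\end{corollary}

The case $\Gsf_T = \Gsf$ is the main theorem of \cite{KZ}.

\subsection{The real hyperbolic case}

For real hyperbolic spaces we remove the assumption on the covolume.

\begin{theorem} \label{thm:hyperbolic}
Conjecture~\ref{conj} holds for $\Gsf = \mathsf{SO}^\circ(n,1)$, for every $n \ge 2$. That is, if the support of $\msf$ is finite and generates (as a group) a Zariski dense discrete subgroup of $\mathsf{SO}^\circ(n,1)$, then $\nu$ is singular to the Lebesgue measure on $\partial_\infty \Hb^n$.
\end{theorem}

\begin{remark}
For $n = 2$ this is a theorem of B\'enard \cite{Benard}. When $\supp \msf$ generates a lattice $\Ga$ as a \textbf{semigroup}, it was also known if
\begin{itemize}
\item $\Ga$ is non-uniform (Gekhtman--Tiozzo \cite{GT}, Randecker--Tiozzo \cite{RT}),
\item $n = 2$ (Kosenko--Tiozzo \cite{KT}, independently of \cite{Benard}), or
\item $\Ga$ is cocompact and has a convex cocompact codimension-one subgroup, which is automatic for $n = 3$ (Bogachev \cite{Bogachev}).
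\end{itemize}
The existence of such subgroups is open in general, for instance for arithmetic lattices of the second type in odd dimensions $n \ge 5$; see \cite{Bogachev}. Sakamoto \cite{Sakamoto} proved the analogous singularity for Poisson--Voronoi tessellations of $\Hb^n$.
\end{remark}

As in \cite{KT, Bogachev}, we play the fact that a walk with bounded steps cannot jump over a wall against the non-degeneracy of the Liouville kernel. In place of one wall with a large stabilizer, we use many nearby walls and a dimension count in the spirit of Colding--Minicozzi \cite{CM} and Kleiner \cite{Kleiner}. No Martin boundary theory is needed. We do not prove Conjecture~\ref{conj} for lattices in other Lie groups.

\section{Lie groups and random walks} \label{sec:prelim}

Dividing by the center does not change $X$, $\Fc$, or $\nu$, and does not increase the entropy. So we assume that $\Gsf = \prod_{i \in \Ic} \Gsf_i$ is a product of simple groups with trivial center. Fix an Iwasawa decomposition $\Gsf = \Ksf (\exp \fa) \Nsf$ with $(\exp \fa) \Nsf < \Psf$. Let $\fa^+ = \oplus_i \fa_i^+$ be the closed positive Weyl chamber, $\kappa : \Gsf \to \fa^+$ the Cartan projection, $\Nsf^-$ the unipotent group opposite to $\Nsf$, and $\Wsf \subset \Ksf$ a set of representatives of the Weyl group. We write $e^a = \exp a$. We give $X = \Gsf/\Ksf$ the metric induced by the Killing form, and set $o := [\Ksf]$ and
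$$
\Bc_R := \{ g \in \Gsf : \dist_X(o, go) < R \}.
$$
The constants implicit in $\lesssim$ and $\asymp$ may depend on $\Gsf$, $\Ga$, $\msf$, and on fixed radii such as $R$, but not on the other parameters.

\subsection{Weyl chambers and the Iwasawa cocycle}

For $\xi = k\Psf \in \Fc$ with $k \in \Ksf$, and $a \in \fa^+$, let
$$
\xi(a) := k e^a o \in X.
$$
The distance between asymptotic geodesic rays is non-increasing, so
\begin{equation} \label{eqn:asymptotic}
\dist_X(g e^a o, h e^a o) \le \dist_X(go, ho) \quad \text{if } g\Psf = h\Psf \text{ and } a \in \fa^+.
\end{equation}
For the same reason, $\dist_X(o, e^a u e^{-a} o) \le \dist_X(o, uo)$ for $u \in \Nsf^-$ and $a \in \fa^+$.

Let $\Leb$ be the $\Ksf$-invariant probability measure on $\Fc$. The Iwasawa cocycle $B : \Gsf \times \Fc \to \fa$ is determined by $gk \in \Ksf e^{B(g, k\Psf)} \Nsf$ for $k \in \Ksf$. If $\Psi \in \fa^*$ is the sum of the positive roots, with multiplicities, then
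$$
\frac{d g_* \Leb}{d \Leb}(g \eta) = e^{\Psi(B(g, \eta))}.
$$
By Kostant's convexity theorem, $\norm{B(g,\eta)} \le \norm{\kappa(g)}$ and $\abs{\Psi(B(g,\eta))} \le \Psi(\kappa(g))$.

\begin{lemma} \label{lem:tracking}
Let $\nu \ll \Leb$ be a probability measure and $\epsilon > 0$. There is $R > 0$ such that for every $g \in \Gsf$, the inequalities
$$
\dist_X\big(go, (g\eta)(\kappa(g))\big) < R \quad \text{and} \quad \norm{B(g,\eta) - \kappa(g)} < R
$$
hold for all $\eta$ in a set of $\nu$-measure at least $1 - \epsilon$.
\end{lemma}

\begin{proof}
Since $\Nsf^- \Psf$ is conull in $\Fc$, there is a compact set $U \subset \Nsf^-$ such that $\nu(\ell^{-1} U \Psf) \ge 1 - \epsilon$ for all $\ell \in \Ksf$. Write $g = k e^a \ell$ with $a = \kappa(g)$ and $k, \ell \in \Ksf$. Let $\eta = \ell^{-1} u \Psf$ with $u \in U$, and set $u' := e^a u e^{-a}$. Then $g\eta = k u' \Psf$ and $\dist_X(go, k u' e^a o) = \dist_X(o, uo)$. By \eqref{eqn:asymptotic}, the first quantity is at most $2\dist_X(o, uo)$. The same bound holds for the second, because the cocycle relation gives $B(g, \eta) = a + B(u', \Psf) - B(u, \Psf)$.
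\end{proof}

\subsection{Random walks}

Let $\msf$, $\Ga$, and $\nu$ be as in the introduction, and let $\omega_n = \ga_1 \cdots \ga_n$ be a product of independent elements with law $\msf$. The semigroup generated by $\supp \msf$ is Zariski dense \cite[Lemma 6.15]{BQ}, so the following classical theorem applies.

\begin{theorem}[{\cite{GR, GM}; see \cite[Lemma 2.4]{KZ}, \cite[Theorem 10.9]{BQ}}] \label{thm:LLN}
Almost surely, $\alpha(\kappa(\omega_n)) \to + \infty$ for every simple root $\alpha$. If $\msf$ has a finite first moment, then $\kappa(\omega_n)/n$ converges almost surely to a non-random vector in the interior of $\fa^+$.
\end{theorem}

Since $\Ga$ preserves the class of $\Leb$, the absolutely continuous part of $\nu$ is stationary. By uniqueness, \emph{either $\nu$ is singular to $\Leb$, or $\nu \ll \Leb$}.

\begin{proposition} \label{prop:moment}
If $\nu \ll \Leb$ and $H(\msf) < + \infty$, then $\msf$ has a finite first moment.
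\end{proposition}

\begin{proof}
Let $u := \log (d\nu / d\Leb)$. For $g \in \supp \msf$, the inequality $\nu \ge \msf(g) g_* \nu$ gives
$$
u(g\eta) \ge u(\eta) + \Psi(B(g,\eta)) + \log \msf(g) \quad \text{for } \nu\text{-a.e. } \eta.
$$
Fix $L > 0$ and let $h(s) := \min(\max(s, 0), L)$. This function is bounded, non-decreasing, and $1$-Lipschitz. By stationarity, $\sum_g \msf(g) \int h(u(g\eta)) \, d\nu(\eta) = \int h(u) \, d\nu$. Hence
\begin{equation} \label{eqn:entropy}
\sum_g \msf(g) \int \Big[ h\big(u(\eta) + \Psi(B(g,\eta))\big) - h(u(\eta)) \Big] d\nu(\eta) \le H(\msf).
\end{equation}
Set $t_g := \Psi(\kappa(g))$. By Lemma~\ref{lem:tracking} there is $C$, independent of $g$ and $L$, such that $\abs{u(\eta)} \le C$ and $\Psi(B(g,\eta)) \ge t_g - C$ on a set of $\nu$-measure at least $3/4$. On this set the integrand in \eqref{eqn:entropy} is at least $h(t_g) - 3C$. Elsewhere it is at least $-h(t_g)$. Thus $\sum_g \msf(g) h(t_g) \le 2H(\msf) + 6C$. Now let $L \to +\infty$ and use $t_g \asymp \dist_X(o, go)$.
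\end{proof}

\subsection{Spherical functions} \label{subsec:spherical}

We refer to \cite{GV} for background. A positive definite spherical function $\zeta$ of $\Gsf$ satisfies $\Delta \zeta = - \lambda(\zeta) \zeta$ with $\lambda(\zeta) \ge 0$. It is a product of positive definite spherical functions $\zeta_i$ of the factors, and $\lambda(\zeta) = \sum_i \lambda(\zeta_i)$. Set $\bar\lambda := \min(\lambda, 1)$.

\begin{lemma} \label{lem:spherical}
There is $c > 0$ such that for all $i \in \Ic$, all $\zeta_i$ as above, and all $a \in \fa_i$,
$$
\abs{\zeta_i(e^a)} \lesssim e^{- c \bar\lambda(\zeta_i) \norm{a}} \quad \text{and} \quad \abs{1 - \zeta_i(e^a)} \lesssim \bar\lambda(\zeta_i) (1 + \norm{a}).
$$
\end{lemma}

\begin{proof}
The Harish-Chandra function $\Xi$ of $\Gsf_i$ decays exponentially. If $\rank \Gsf_i \ge 2$, there is $\theta > 0$ such that $\abs{\zeta_i} \le \Xi^\theta$ for every $\zeta_i \not\equiv 1$ \cite{Cowling, CHH}. Integrating against the heat kernel at time one shows that $e^{-\lambda(\zeta_i)}$ is then bounded away from $1$, and both estimates follow.

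If $\rank \Gsf_i = 1$, let $\rho := \frac{1}{2} \Psi|_{\fa_i}$. Either $\abs{\zeta_i} \le \Xi$ and $\lambda(\zeta_i) \ge \norm{\rho}^2$, and we conclude as before, or
$$
\zeta_i(g) = \int e^{-\theta \rho(B(g, \xi))} d\Leb(\xi) \quad \text{and} \quad \lambda(\zeta_i) = \theta (2 - \theta) \norm{\rho}^2
$$
for some $\theta \in [0,1]$. In the latter case $e^{-\theta \norm{\rho} \norm{a}} \le \zeta_i(e^a) \le \Xi(e^a)^\theta$, the upper bound being Jensen's inequality.
\end{proof}

Let $\Ga < \Gsf$ be any discrete subgroup, $Y := \Ga \ba \Gsf$, and let $\pi$ be the representation of $\Gsf$ on $L^2(Y)$ by right translation. Let $Y_R \subset Y$ be the image of $\Bc_R$ and $\chi_R$ its indicator function. The fibers of $\Bc_R \to Y_R$ have bounded cardinality. By the Bochner--Godement theorem, $\chi_1$ has a \emph{spectral measure}: a finite measure $\sigma$ on the set of positive definite spherical functions such that
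$$
\ip{\pi(g) \chi_1, \chi_1} = \int \zeta(g) \, d\sigma(\zeta).
$$
Its image under $\lambda$ is the spectral measure of $\chi_1$ for $-\Delta$ acting on $L^2(\Ga \ba X)$. If $\beta$ is a bi-$\Ksf$-invariant probability measure, then applying $\pi(\beta)$ multiplies spectral measures by $\abs{\int \zeta \, d\beta}^2 \le 1$. Taking for $\beta_R$ the normalized Haar measure on $\Bc_{R+1}$, we have the pointwise bound
\begin{equation} \label{eqn:domination}
\chi_R \lesssim \pi(\beta_R) \chi_1.
\end{equation}

\section{Return estimates for Weyl chambers} \label{sec:return}

In this section $\Ga < \Gsf$ is an arbitrary discrete subgroup. Fix $I \subset \Ic$. For $S > 0$ let
$$
Q_S := \{ a \in \oplus_{i \in I} \fa_i : \norm{a_i} \le S \text{ for all } i \in I \} \quad \text{and} \quad Q_S^+ := Q_S \cap \fa^+.
$$
We write $\abs{\cdot}$ for the Lebesgue measure on $\oplus_{i \in I} \fa_i$, which is a unit mass if $I = \emptyset$. Define
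\begin{align*}
q_{I,R}(S) & := \frac{1}{\abs{Q_S}} \Big\| \int_{Q_S} \pi(e^a) \chi_R \, da \Big\|_2^2, \qquad q_I(S) := q_{I,1}(S), \\
n_{I,R,S}(\xi) & := \abs{ \{ a \in Q_S^+ : \dist_X(\xi(a), \Ga o) < R \} }.
\end{align*}
In terms of the spectral measure,
\begin{equation} \label{eqn:q spectral}
q_I(S) = \int \prod_{i \in I} r_S(\zeta_i) \, d\sigma(\zeta), \qquad r_S(\zeta_i) := \frac{1}{\abs{D}} \int_{D} \int_{D} \zeta_i(e^{a - b}) \, da \, db \ge 0,
\end{equation}
where $D$ is the ball of radius $S$ in $\fa_i$.

\begin{lemma} \label{lem:q} For $S \ge 1$ the following hold.
\begin{enumerate}
\item $q_{I,R}(S) \asymp q_I(S) \asymp q_I(2S)$ for each $R \ge 1$.
\item $1 \lesssim q_I(S') \lesssim q_I(S)$ whenever $1 \le S' \le S$.
\item $\int n_{I,R,S} \, d\Leb \asymp q_I(S)$ for each $R \ge 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $c_R(a) := \ip{\pi(e^a) \chi_R, \chi_R}$ is non-negative and invariant under the Weyl group, and
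$$
q_{I,R}(S) = \int c_R(a) \frac{\abs{Q_S \cap (Q_S + a)}}{\abs{Q_S}} \, da.
$$
The weight is at most $1$, vanishes outside $Q_{2S}$, and is bounded below on $Q_S$. Since $Q_S$ is covered by a bounded number of translates of $Q_{S/2}$, positivity and the triangle inequality give $q_{I,R}(S) \lesssim q_{I,R}(S/2)$. Therefore $q_{I,R}(S) \asymp \int_{Q_S} c_R$. Moreover $q_I(S) \le q_{I,R}(S) \lesssim q_I(S)$ by \eqref{eqn:domination}, because the integrand in \eqref{eqn:q spectral} is non-negative. This proves (1) and (2).

The map $g \mapsto g\Psf$ sends the Haar measure on $\Bc_1$ to a multiple of $\Leb$. So by \eqref{eqn:asymptotic}, for $a \in \fa^+$ and $R \ge 2$,
$$
c_1(a) \lesssim \Leb \{ \xi : \dist_X(\xi(a), \Ga o) < R \} \lesssim c_{R+1}(a).
$$
Integrating over $Q_S^+$ proves (3).
\end{proof}

The main estimate concerns the set swept out by $Y_R$ under a box,
$$
\Sc_{R,S} := \{ y \in Y : y e^a \in Y_R \text{ for some } a \in Q_S \}.
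$$
It is an analogue of the capacity bounds for multiparameter Markov processes (see \cite{Khoshnevisan}). The use of iterated one-dimensional maximal functions is borrowed from the theory of Poisson integrals (see \cite{KW}).

\begin{proposition} \label{prop:sweep}
For each $R > 0$ and all $S \ge 1$, we have $\Vol(\Sc_{R,S}) \lesssim \abs{Q_S} / q_I(S)$.
\end{proposition}

\begin{proof}
Choose root vectors $Z_1, \dots, Z_p$, ordered by height, so that
$$
u(t) := \exp(t_1 Z_1) \cdots \exp(t_p Z_p)
$$
defines a diffeomorphism $\Rb^p \to \Nsf^-$. The open sets $w \Nsf^- \Psf$, $w \in \Wsf$, cover $\Fc$. Hence there is a cube $J \subset \Rb^p$ centered at $0$ such that
\begin{equation} \label{eqn:charts}
\int F \, d\Leb \lesssim \sum_{w \in \Wsf} \int_J F(g w u(t) \Psf) \, dt
\end{equation}
for all Borel functions $F \ge 0$ and all $g \in \Bc_R$. Let $R' := R + 2 + \max_{t \in J} \dist_X(o, u(t) o)$ and
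$$
\Phi(y) := \int_{Q_{2S}} \chi_{R'}(y e^b) \, db.
$$
By Lemma~\ref{lem:q}, $\norm{\Phi}_2^2 \lesssim \abs{Q_S} q_I(S)$.

Let $y \in \Sc_{R,S}$, say $y e^a = \Ga g$ with $a \in Q_S$ and $g \in \Bc_R$. Restricting the integral defining $\Phi$ to $a + \Ad(w) Q_S^+$, and using the $\Ksf$-invariance of $\chi_{R'}$ and \eqref{eqn:asymptotic}, we get
$$
\Phi\big(y e^a w u(t) w^{-1} e^{-a}\big) \ge \int_{Q_S^+} \chi_{R'}\big(\Ga g w u(t) e^b\big) \, db \ge n_{I,2,S}(g w u(t) \Psf).
$$
By \eqref{eqn:charts} and Lemma~\ref{lem:q},
\begin{equation} \label{eqn:large average}
\sum_{w \in \Wsf} \int_J \Phi\big(y e^a w u(t) w^{-1} e^{-a}\big) \, dt \gtrsim q_I(S).
\end{equation}

Consider the operators
$$
M_{w,j} F(y) := \sup_{\tau > 0} \frac{1}{2\tau} \int_{-\tau}^{\tau} \abs{F\big(y \exp(s \Ad(w) Z_j)\big)} ds.
$$
They are bounded on $L^2(Y)$ by the maximal ergodic theorem for flows preserving a $\sigma$-finite measure. Conjugation by $e^a$ multiplies each $\Ad(w) Z_j$ by a positive scalar. So, integrating in $t_p, \dots, t_1$ successively, we bound the left side of \eqref{eqn:large average} by a constant times $\sum_w M_{w,1} \cdots M_{w,p} \Phi(y)$. Chebyshev's inequality now gives
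$$
\Vol(\Sc_{R,S}) \lesssim \norm{\Phi}_2^2 / q_I(S)^2 \lesssim \abs{Q_S} / q_I(S). \qedhere
$$
\end{proof}

We record two consequences. The first will be used for Theorem~\ref{thm:main} and the second for Theorem~\ref{thm:gap}.

\begin{corollary} \label{cor:hitting}
Let $I = \Ic$ and $R > 0$. For $a \in \fa^+$ and $S \ge 1$, the set
$$
H_{a,S} := \{ \xi \in \Fc : \dist_X(\xi(a + b), \Ga o) < R \text{ for some } b \in Q_S^+ \}
$$
satisfies
$$
\Leb(H_{a,S})^2 \lesssim \frac{\abs{Q_S}}{q_{\Ic}(S)} \int \abs{\zeta(e^a)}^2 d\sigma(\zeta).
$$
\end{corollary}

\begin{proof}
Let $\Sc := \Sc_{R+2,S}$ and $F(y) := \int_{\Ksf} \mathbf{1}_{\Sc}(yk) \, dk$. Then $F$ is $\Ksf$-invariant and $\norm{F}_2^2 \le \Vol(\Sc)$.

Every $k$ in some neighborhood of the identity in $\Ksf$ factors as $k = up$ with $u \in \Nsf^- \cap \Bc_1$ and $p \in \Psf \cap \Bc_1$. Fix such a $k$. Suppose that $h \in \Bc_1$ and $\xi := h\Psf \in H_{a,S}$, and let $g := h e^a u^{-1} e^{-a} \in \Bc_2$. Then $g e^a k = h e^a p$. By \eqref{eqn:asymptotic}, $\dist_X(h e^a p e^b o, \xi(a+b)) < 2$ for all $b \in \fa^+$, so $\Ga g e^a k \in \Sc$. The map $h \mapsto g$ preserves Haar measure, and therefore
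$$
\Leb(H_{a,S}) \lesssim \Vol \{ y \in Y_2 : y e^a k \in \Sc \}.
$$
Integrating over $k$ and using \eqref{eqn:domination}, we obtain
$$
\Leb(H_{a,S}) \lesssim \ip{\pi(e^a) F, \pi(\beta_2) \chi_1} \le \norm{F}_2 \Big( \int \abs{\zeta(e^a)}^2 d\sigma(\zeta) \Big)^{1/2}.
$$
In the last step we replaced $\pi(e^a)$ by its average over $\Ksf e^a \Ksf$, which is allowed since both vectors are $\Ksf$-invariant. Now apply Proposition~\ref{prop:sweep}.
\end{proof}

\begin{corollary} \label{cor:typical}
Let $I \subset \Ic$ and let $E \subset \Fc$ be a Borel set with $\Leb(E) > 0$. There are $R, c > 0$ such that for all $S \ge 1$,
$$
\Leb \{ \xi \in E : n_{I,R,S}(\xi) \ge c \, q_I(S) \} \ge c.
$$
\end{corollary}

\begin{proof}
The Poisson transform is isometric on $L^\infty(\Fc)$ \cite{F63}, so $h_* \Leb(E) > 1 - 1/\# \Wsf$ for all $h$ in a non-empty open subset of $\Gsf$. For such $h$, the set of $k \in \Ksf$ with $h k w \Psf \in E$ for all $w \in \Wsf$ has positive measure. By Fubini's theorem there are $R \ge 1$ and a set $O \subset \Bc_R$ of positive Haar measure such that $g w \Psf \in E$ for all $g \in O$ and $w \in \Wsf$.

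For $\epsilon > 0$ let
$$
A := \Big\{ y \in Y_R : \int_{Q_S} \chi_R(y e^b) \, db < \epsilon \, q_I(S) \Big\}.
$$
The function $y \mapsto \int_{Q_{S/2}} \mathbf{1}_A(y e^a) \, da$ vanishes outside $\Sc_{R,S}$. It is at most $\epsilon \, q_I(S)$, because if $y e^{a_0} \in A$ with $a_0 \in Q_{S/2}$, then $Q_{S/2} \subset a_0 + Q_S$. Its integral over $Y$ is $\abs{Q_{S/2}} \Vol(A)$. So $\Vol(A) \lesssim \epsilon$ by Proposition~\ref{prop:sweep}.

Fix $\epsilon$, independently of $S$, so that $\Ga g \notin A$ for $g$ in at least half of $O$. The Weyl group translates of $Q_S^+$ cover $Q_S$. Hence for each such $g$ there is $w \in \Wsf$ with
$$
n_{I,2R,S}(g w \Psf) \ge \int_{Q_S^+} \chi_R(\Ga g w e^b) \, db \ge \frac{\epsilon \, q_I(S)}{\# \Wsf}.
$$
Since $g \mapsto g w \Psf$ sends the Haar measure on $\Bc_R$ to a multiple of $\Leb$, the claim follows with $2R$ in place of $R$.
\end{proof}

\section{Decay of the spectral measure} \label{sec:thick}

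\begin{proposition} \label{prop:decay}
Let $\Ga < \Gsf$ be a discrete subgroup such that
\begin{enumerate}
\item $\Vol(\Ga \ba \Gsf) = + \infty$, and
\item for each factor $\Gsf_i \cong \mathsf{PSL}(2,\Rb)$, the translation lengths of the hyperbolic elements of $\Ga \cap \Gsf_i$ are bounded away from zero.
\end{enumerate}
Then $\sigma \{ \lambda \le t \} \lesssim \sqrt{t}$ for all $t > 0$.
\end{proposition}

For spaces of bounded geometry this follows from the one-dimensional Nash inequality. We will reduce to that argument by finding a path to infinity inside a thick part.

Let $\fg = \fk \oplus \fp$ be the Cartan decomposition, $\Theta$ the Cartan involution, and $\norm{\cdot}$ the associated Euclidean norm on $\fg$. For $x = go$ let $\norm{Z}_x := \norm{\Ad(g^{-1}) Z}$. Define
$$
\Zc := \{ Z \in \fg \smallsetminus \{0\} : \exp Z \in \Ga \}, \quad s(x) := \inf_{Z \in \Zc} \norm{Z}_x, \quad T_\delta := \{ x \in X : s(x) \ge \delta \}.
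$$
The \emph{thick parts} $T_\delta$ are closed and $\Ga$-invariant. The next lemma is due to Gelander--Levit--Margulis \cite[Theorem 1.7]{GLM}. Since they state it for manifolds, we include the deduction from their key inequality.

\begin{lemma} \label{lem:GLM}
If $\Ga \ba T_\delta$ is bounded for every $\delta > 0$, then $\Vol(\Ga \ba \Gsf) < +\infty$.
\end{lemma}

\begin{proof}
Iterating \cite[Theorem 1.5]{GLM} gives $\theta > 0$ and a bi-$\Ksf$-invariant probability measure $\beta$, whose support generates $\Gsf$, such that
$$
\sup_{n \ge 1} \, \sup_{g \in \Bc_1} \int s(g h o)^{-\theta} d\beta^{*n}(h) < + \infty.
$$
By the hypothesis and Markov's inequality, $\inf_n \ip{\pi(\beta)^n \chi_R, \chi_1} > 0$ for some $R$. The mean ergodic theorem yields a non-zero vector fixed by $\pi(\beta)$. By strict convexity it is fixed by $\supp \beta$, and hence it is constant.
\end{proof}

The following proof adapts the Morse function of Gelander \cite{Gelander}, with Lie algebra norms in place of displacement functions.

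\begin{lemma} \label{lem:thick}
Under the hypotheses of Proposition~\ref{prop:decay}, $\Ga \ba T_\delta$ has an unbounded connected component for some $\delta > 0$.
\end{lemma}

\begin{proof}
Suppose that all components of all the sets $\Ga \ba T_\delta$ are bounded. For $\epsilon > 0$, let
$$
\Zc_\epsilon := \{ Z \in \Zc : \inf_{x \in X} \norm{Z}_x^2 \le \epsilon \} \quad \text{and} \quad \ell_Z(x) := \norm{Z}_x^2 - \inf_{x' \in X} \norm{Z}_{x'}^2.
$$
For every sufficiently small $\epsilon$ the following hold.
\begin{itemize}
\item[(a)] For each $x$, the operators $\ad Z$ with $Z \in \Zc$ and $\norm{Z}_x^2 \le 2\epsilon$ are simultaneously triangularizable over $\Cb$. Indeed, by the Zassenhaus lemma \cite[Theorem 8.16]{Raghunathan} the elements $\exp Z$ lie in a connected nilpotent Lie subgroup. Lie's theorem applies to this subgroup, and $\ad Z$ is a power series in $\Ad(\exp Z) - 1$.
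\item[(b)] The sets $\{ \ell_Z \le \epsilon \}$, $Z \in \Zc_\epsilon$, form a locally finite family. Indeed, $\Ga$ is discrete, and $\exp$ is injective on $\Zc_\epsilon$ because the eigenvalues of $\ad Z$ are small.
\item[(c)] The translation lengths in hypothesis (2) exceed $\sqrt{\epsilon}$.
\end{itemize}
For $V \in \fp$ the operator $\ad V$ is symmetric. Hence $t \mapsto \norm{Z}^2_{\exp(tV) o} = \| e^{-t \ad V} Z \|^2$ is convex, and strictly convex unless $[V, Z] = 0$. Differentiating shows that the gradient of $\ell_Z$ at $o$ is $2[Z, \Theta Z] \in \fp$.

\medskip

\noindent \textbf{Claim 1:} For $Z \in \Zc_\epsilon$, the set $\{ \ell_Z = 0 \}$ is empty or a closed submanifold of codimension at least two.

\medskip

After conjugating, assume $\ell_Z(o) = 0$. By convexity, the set is $\{ \exp(V) o : V \in \fp, \ [V, Z] = 0 \}$, and its codimension is the rank of $\ad Z|_{\fp}$. Write $Z = Z_{\fk} + Z_{\fp}$. An element of $\fp$ commuting with $Z$ commutes with both summands. If $Z_{\fk} \ne 0$, then $\ad Z_{\fk}|_{\fp}$ is skew-symmetric and non-zero, so it has rank at least two. Otherwise we may assume $Z \in \fa^+$, and the rank is the number of positive roots not vanishing at $Z$, counted with multiplicity. This number equals one only if $Z$ lies in a factor $\mathfrak{sl}(2,\Rb)$, which is excluded by (c). This proves Claim 1.

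\medskip

Choose a smooth function $b : (0, +\infty) \to [0, +\infty)$ with $b' < 0$ on $(0, \epsilon)$, $b = 0$ on $[\epsilon, +\infty)$, and $b(t) \to +\infty =: b(0)$ as $t \to 0$. Let
$$
\psi := \sum_{Z \in \Zc_\epsilon} b \circ \ell_Z : X \to [0, +\infty].
$$
By (b) and Claim 1, $\psi$ is continuous and $\Ga$-invariant, and it is smooth on the connected open set $\{ \psi < +\infty \}$. It vanishes on $T_{\sqrt{2\epsilon}}$, and each set $\{ \psi \le c \}$ with $c < +\infty$ lies in some $T_\delta$.

\medskip

\noindent \textbf{Claim 2:} $\psi$ has no critical point in $\{ 0 < \psi < + \infty \}$.

\medskip

After conjugating, assume that $o$ is such a point. Then $\sum_Z w_Z [Z, \Theta Z] = 0$, where $Z$ runs over the non-empty finite set of elements of $\Zc_\epsilon$ with $\ell_Z(o) < \epsilon$, and $w_Z := -b'(\ell_Z(o)) > 0$. Since $(\ad Z)^* = - \ad \Theta Z$, we get
$$
\sum_Z w_Z [\ad Z, (\ad Z)^*] = 0.
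$$
By (a), all these $\ad Z$ are upper triangular in one orthonormal basis of $\fg \otimes \Cb$. For an upper triangular matrix $A$, the first diagonal entry of $[A, A^*]$ is $\sum_{j > 1} \abs{A_{1j}}^2$. So the first row of each $\ad Z$ vanishes off the diagonal, and by induction each $\ad Z$ is diagonal. Thus $[Z, \Theta Z] = 0$, and $o$ minimizes the convex function $\ell_Z$. This contradicts $\psi(o) < +\infty$ and proves Claim 2.

\medskip

Any two points of $\{ \psi \le 1 \}$ are joined by a path in $\{ \psi \le c \}$ for some $c < +\infty$. The component of $\Ga \ba \{ \psi \le c \}$ containing the image of this path is compact, by our assumption. Its preimage in $X$ is forward invariant under the flow of $-\nabla \psi$. By compactness and Claim 2, on this preimage the flow exists for all positive times and $\norm{\nabla \psi}$ is bounded below where $\psi \ge 1$. So the flow pushes the path into $\{ \psi \le 1 \}$ in finite time, while its endpoints never leave that set.

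Thus $\{ \psi \le 1 \}$ is connected, and hence bounded modulo $\Ga$. In particular $\Ga \ba T_{\sqrt{2\epsilon}}$ is bounded. As $\epsilon$ is arbitrarily small, Lemma~\ref{lem:GLM} contradicts hypothesis (1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Take a maximal $1$-separated subset of an unbounded component of $\Ga \ba T_\delta$, and join points at distance at most $3$. The resulting graph is infinite, connected, and locally finite, so it contains a ray. Lifting it, we get $x_0, x_1, \ldots \in T_\delta$ with $\dist_X(x_j, x_{j+1}) \le 3$ and $\dist_X(x_j, \Ga x_l) \ge 1$ for $j \ne l$.

Let $L := \dist_X(o, x_0) + 1$. Since $x_j \in T_\delta$, the number of $\ga \in \Ga$ moving $x_j$ by at most $2L + 6$ is bounded independently of $j$. Hence the balls of radius $L + 3$ centered at the points $\ga x_j$, indexed by the pairs $(\ga, j)$, have bounded overlap.

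Let $F$ be the spectral projection of $\chi_1$ to $[0,t]$ for $-\Delta$. Then
$$
\norm{F}_2^2 = \ip{F, \chi_1} = \sigma\{ \lambda \le t \} \quad \text{and} \quad \norm{\nabla F}_2 \le \sqrt{t} \norm{F}_2.
$$
Let $F_j$ be the mean of the lift of $\abs{F}$ over the ball of radius $L$ centered at $x_j$. By the bounded overlap and the Poincar\'e inequality on balls in $X$, we have $\sum_j F_j^2 \lesssim \norm{F}_2^2$ and $\sum_j (F_j - F_{j+1})^2 \lesssim \norm{\nabla F}_2^2$. Therefore
$$
\sigma\{ \lambda \le t \}^2 \lesssim F_0^2 = \sum_{j \ge 0} (F_j^2 - F_{j+1}^2) \lesssim \norm{F}_2 \norm{\nabla F}_2 \le \sqrt{t} \, \sigma\{ \lambda \le t \}. \qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Suppose that $\Vol(\Ga \ba \Gsf) = +\infty$, $H(\msf) < +\infty$, and $\nu$ is not singular. Then $\nu \ll \Leb$, and $\msf$ has a finite first moment by Proposition~\ref{prop:moment}. We will find incompatible estimates for the positive non-increasing function
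$$
\mathcal{E}(T) := \int e^{-T \bar\lambda(\zeta)} d\sigma(\zeta), \qquad T \ge 1.
$$
In this section $I = \Ic$.

\begin{lemma} \label{lem:fast}
We have $\mathcal{E}(T) \lesssim T^{-1/2}$.
\end{lemma}

\begin{proof}
It suffices to check hypothesis (2) of Proposition~\ref{prop:decay}. Suppose that $\Gsf_i \cong \mathsf{PSL}(2,\Rb)$ and that $\Ga \cap \Gsf_i$ is non-trivial. The projection $\Ga_i$ of $\Ga$ to $\Gsf_i$ is Zariski dense, hence discrete or dense. Its closure normalizes the discrete group $\Ga \cap \Gsf_i$ and $\Gsf_i$ is simple, so $\Ga_i$ is discrete.

The projection of $\msf$ generates $\Ga_i$, has a finite first moment, and has an absolutely continuous stationary measure. In rank one this forces $\Ga_i$ to be a lattice \cite[Theorem 1.5]{KZ}. The translation lengths of hyperbolic elements in a lattice are bounded away from zero, and $\Ga \cap \Gsf_i < \Ga_i$.
\end{proof}

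\begin{lemma} \label{lem:E and q}
For $S \ge 1$, we have $\mathcal{E}(S) \lesssim p(S) := q_{\Ic}(S) / \abs{Q_S}$.
\end{lemma}

\begin{proof}
The number $p(S)$ is the $\sigma$-integral of the mean of $\zeta(e^{a-b})$ over $a, b \in Q_S$. This mean is non-negative. By Lemma~\ref{lem:spherical} there is $c_0 > 0$ such that it is at least $1/2$ when $\bar\lambda(\zeta) \le c_0/S$. So by Lemma~\ref{lem:q}, for $1 \le s \le S$,
$$
\sigma\{ S \bar\lambda \le c_0 s \} \le 2 p(S/s) \lesssim s^{\dim \fa} p(S).
$$
The resulting bound also holds for $s > S$, because $\sigma$ is finite and $S^{\dim \fa} p(S) \gtrsim 1$. Thus $\sigma\{ S \bar\lambda \le s \} \lesssim (1 + s)^{\dim \fa} p(S)$ for all $s \ge 0$. Integrate against $e^{-s} ds$.
\end{proof}

\begin{lemma} \label{lem:slow}
There is $C > 1$ such that for every $L > 1$ we have $\mathcal{E}(T) \le C \mathcal{E}(LT)$ for all sufficiently large $T$.
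\end{lemma}

\begin{proof}
Let $v$ be the limit of $\kappa(\omega_n)/n$ in Theorem~\ref{thm:LLN}, and let $R$ be given by Lemma~\ref{lem:tracking} for $\epsilon = 1/4$. For $\tau \in (0, 1/2)$ and $n \in \Nb$, set
$$
a := (1 - \tau) n v \quad \text{and} \quad S := 2 \tau n \norm{v}.
$$
The constants below do not depend on $\tau$ or $n$. Since $v$ is in the interior of $\fa^+$, for $n$ large in terms of $\tau$ we have $S \ge 1$ and $\Prob(\kappa(\omega_n) \in a + Q_S^+) \ge 3/4$. If $\eta$ has law $\nu$ and is independent of $\omega_n$, then $\omega_n \eta$ has law $\nu$. So Lemma~\ref{lem:tracking} shows that $\nu(H_{a,S}) \ge 1/2$. By absolute continuity, $\Leb(H_{a,S}) \gtrsim 1$.

Each component of $a$ satisfies $\norm{a_i} \gtrsim n$, and $\sum_i \bar\lambda(\zeta_i) \ge \bar\lambda(\zeta)$. Hence Lemma~\ref{lem:E and q}, Corollary~\ref{cor:hitting}, and Lemma~\ref{lem:spherical} give
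$$
\mathcal{E}(2 \tau n \norm{v}) \lesssim p(S) \lesssim \int \abs{\zeta(e^a)}^2 d\sigma(\zeta) \lesssim \mathcal{E}(cn)
$$
for some constant $c > 0$. Given $L$, fix $\tau$ with $4 L \tau \norm{v} \le c$. For $T$ large, choose $n$ with $LT \le cn \le 2LT$. Then $2 \tau n \norm{v} \le T$, and the lemma follows by monotonicity.
\end{proof}

Fix $L > C^2$ and a large $T$. Lemma~\ref{lem:slow} gives $\mathcal{E}(L^j T) \ge C^{-j} \mathcal{E}(T)$ for all $j \in \Nb$, while Lemma~\ref{lem:fast} gives $\mathcal{E}(L^j T) \lesssim L^{-j/2}$. This contradiction proves Theorem~\ref{thm:main}. \qed

\section{Proofs of Theorem~\ref{thm:gap} and Corollary~\ref{cor:T}}

We first show that if $\nu$ is absolutely continuous, then returns to $\Ga o$ which stay bounded in one factor are negligible among all returns.

\begin{proposition} \label{prop:walls}
Suppose $\nu \ll \Leb$. Let $i \in \Ic$ and $I := \Ic \smallsetminus \{i\}$. Then $q_I(S) / q_{\Ic}(S) \to 0$ as $S \to + \infty$.
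\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor:typical} to a set of positive measure on which $d\nu/d\Leb$ is bounded below. We get $R \ge 1$ and $c, \epsilon > 0$ such that for all $S \ge 1$,
$$
E_S := \{ \xi : n_{I,R,S}(\xi) \ge c \, q_I(S) \} \quad \text{satisfies} \quad \nu(E_S) \ge 2\epsilon.
$$
Enlarge $R$ so that Lemma~\ref{lem:tracking} holds for this $\epsilon$.

Fix $J \in \Nb$. By Theorem~\ref{thm:LLN} there are times $n_1 < \dots < n_J$ and $S_0 > 0$ such that, with probability at least $1 - \epsilon/4$, the vectors $a^{(j)} := \kappa(\omega_{n_j})$ have norm at most $S_0$ and their $\fa_i$-components are pairwise more than $2$ apart. Let $S \ge S_0 + 1$.

Let $\eta$ have law $\nu$ and be independent of the walk. Set $\xi := \omega_{n_J} \eta$ and $\xi_j := \omega_{n_j}^{-1} \xi$. Then $\xi$ and $\xi_j$ have law $\nu$, and $\xi_j$ is independent of $\omega_{n_j}$. Call $j$ \emph{good} if
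$$
\xi_j \in E_S \quad \text{and} \quad \dist_X\big(\omega_{n_j} o, \xi(a^{(j)})\big) < R.
$$
Each $j$ is good with probability at least $\epsilon$. So with probability at least $\epsilon/2$, there are at least $\epsilon J/2$ good indices. With probability at least $\epsilon/4$, this event and the event of the previous paragraph both occur. Assume that they do.

If $j$ is good, then \eqref{eqn:asymptotic} gives $\dist_X\big(\omega_{n_j} \xi_j(b), \xi(a^{(j)} + b)\big) < R$ for all $b \in \fa^+$. Hence
$$
\dist_X\big(\xi(a^{(j)} + b + b'), \Ga o\big) < 2R + 1
$$
whenever $b$ belongs to the set measured by $n_{I,R,S}(\xi_j)$ and $b' \in \fa_i^+$ has norm at most $1$. For different $j$, the sets of vectors $a^{(j)} + b + b'$ so obtained are disjoint, as their $\fa_i$-components show. Thus
$$
n_{\Ic, 2R+1, 2S}(\xi) \gtrsim J q_I(S).
$$
This holds on a set of $\nu$-measure at least $\epsilon/4$, and so on a set whose Lebesgue measure is bounded below independently of $J$ and $S$. By Lemma~\ref{lem:q}, $q_{\Ic}(S) \gtrsim J q_I(S)$ for all $S \ge S_0 + 1$. Since $J$ is arbitrary, the proposition follows.
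\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $\sigma$-a.e. $\zeta$ we have $\lambda(\zeta) \ge \lambda_0(\Ga \ba X)$, so $\lambda(\zeta_i) \ge \lambda_0(\Ga \ba X) / \# \Ic$ for some $i$. For this $i$, Lemma~\ref{lem:spherical} gives
$$
r_S(\zeta_i) \le \int_{\fa_i} \abs{\zeta_i(e^a)} da \lesssim 1.
$$
All factors in \eqref{eqn:q spectral} are non-negative, so $q_{\Ic}(S) \lesssim \sum_{i \in \Ic} q_{\Ic \smallsetminus \{i\}}(S)$ for all $S \ge 1$. By Proposition~\ref{prop:walls}, $\nu$ is not absolutely continuous. Hence it is singular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:T}]
By Theorem~\ref{thm:gap} it is enough to exclude $\lambda_0(\Ga \ba X) = 0$. In that case $L^2(\Ga \ba \Gsf)$ has almost invariant vectors by Lemma~\ref{lem:spherical}, and hence a non-zero $\Gsf_T$-invariant vector. Since $\Gsf_T$ is normal, the lift of this vector to $\Gsf$ is left invariant under the dense subgroup $\Ga \Gsf_T$. So it is constant, which contradicts $\Vol(\Ga \ba \Gsf) = +\infty$.
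\end{proof}

\section{Real hyperbolic lattices}

We now prove Theorem~\ref{thm:hyperbolic}. Suppose that $\msf$ has finite support and $\nu \ll \Leb$. By Theorem~\ref{thm:main}, $\Ga$ is a lattice.

Set $d := n - 1$. We use the upper half-space model $X = \Rb^d \times (0, +\infty)$ of curvature $-1$, with $o = (0,1)$, $\Fc = \Rb^d \cup \{\infty\}$, and $\overline{X} = X \cup \Fc$. We write $\abs{x}$ for the Euclidean norm and $y(x)$ for the height of a point $x$. For $g \in \Gsf$, the visual measure from $x = go$ is
\begin{equation} \label{eqn:Poisson}
d g_* \Leb(\eta) = c_d \, y(x)^d \abs{x - \eta}^{-2d} d\eta.
\end{equation}
We will often use absolute continuity in the following form:
\begin{equation} \label{eqn:uniform ac}
g_* \nu(A) \to 0 \quad \text{as} \quad g_* \Leb(A) \to 0, \quad \text{uniformly in } g \in \Gsf \text{ and } A \subset \Fc.
\end{equation}

\subsection{Harmonic functions and the Liouville transform}

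For a bounded Borel function $\varphi : \Fc \to \Rb$, define
$$
h_\varphi(\ga) := \int \varphi \, d\ga_* \nu \quad \text{and} \quad \Lc \varphi(\xi) := \int_{\Rb^d} \frac{\varphi(\eta)}{\abs{\xi - \eta}^{2d}} \, d\eta,
$$
where $\ga \in \Ga$ and $\xi \in \Rb^d \smallsetminus \supp \varphi$. We pass from $h_\varphi$ to $\Lc\varphi$ by averaging over the lattice. We use the equidistribution theorem \cite[Th\'eor\`eme 4.1.1]{Roblin}: for some $c > 0$,
\begin{equation} \label{eqn:Roblin}
e^{-dt} \sum_{\dist_X(o, \ga o) \le t} \delta_{\ga o} \otimes \delta_{\ga^{-1} o} \longrightarrow c \Leb \otimes \Leb
\end{equation}
weakly on $\overline{X} \times \overline{X}$ as $t \to + \infty$.

\begin{lemma} \label{lem:positivity}
Let $r > 0$. Suppose that $\varphi$ vanishes on $\{ \abs{\eta} < r \}$ and that $h_\varphi(\ga) \ge 0$ whenever $\abs{\ga o} < r$. Then $\Lc \varphi \ge 0$ on $\{ \abs{\xi} < r \}$.
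\end{lemma}

\begin{proof}
Let $\vartheta \ge 0$ be a continuous function on $\overline{X}$ with compact support in $\{ \abs{x} < r \}$. For $F \in L^1(\Leb)$, let
\begin{align*}
\Lambda_t(F) & := e^{-dt} \sum_{\dist_X(o, \ga o) \le t} \frac{\vartheta(\ga o)}{y(\ga o)^{d}} \int \varphi(\ga \eta) F(\eta) \, d\Leb(\eta) \\
& \phantom{:}= c_d \, e^{-dt} \sum_{\dist_X(o, \ga o) \le t} \vartheta(\ga o) \int_{\Rb^d} \frac{\varphi(\eta) F(\ga^{-1} \eta)}{\abs{\ga o - \eta}^{2d}} \, d\eta.
\end{align*}
By hypothesis, $\Lambda_t(d\nu / d\Leb) \ge 0$.

The sets $\supp \vartheta$ and $\supp \varphi$ are disjoint and compact in $\overline{X}$, so all geodesics between them pass within some fixed distance $R$ of $o$. Thus if $\vartheta(\ga o) \ne 0$, the rays from $o$ to $\ga^{-1} \supp \varphi$ pass within $R$ of $\ga^{-1} o$. This has two consequences.

First, the sets $\ga^{-1} \supp \varphi$ with $\vartheta(\ga o) \ne 0$ and $\dist_X(o, \ga o) \in [j, j+1]$ have overlap bounded independently of $j$. Since $y(\ga o)^{-1} \le e^{\dist_X(o, \ga o)}$, summing over $j \le t$ shows that the functionals $\Lambda_t$ are uniformly bounded on $L^1(\Leb)$.

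Second, suppose that $F$ is continuous on $\overline{X}$. As $\ga \to \infty$ with $\vartheta(\ga o) \ne 0$, we have $F(\ga^{-1} \eta) - F(\ga^{-1} o) \to 0$ uniformly for $\eta \in \supp \varphi$. So \eqref{eqn:Roblin} gives
$$
\Lambda_t(F) \longrightarrow c \, c_d \int \vartheta \, \Lc\varphi \, d\Leb \int F \, d\Leb.
$$
By density this holds for all $F \in L^1(\Leb)$. Taking $F = d\nu/d\Leb$, we get $\int \vartheta \, \Lc\varphi \, d\Leb \ge 0$. Since $\vartheta$ is arbitrary and $\Lc\varphi$ is continuous, the lemma follows.
\end{proof}

Let $\mathcal{V}$ be the space of bounded Borel functions on $\Fc$ which vanish on $\{ \abs{\eta} < 4 \}$. On $\mathcal{V}$ we consider the increasing family of seminorms
$$
[\varphi]_r := \sup \{ \abs{h_\varphi(\ga)} : \ga \in \Ga, \ \abs{\ga o} \le r \}, \qquad 1 \le r \le 2.
$$
Let $L := \max \{ \dist_X(o, go) : g \in \supp \msf \}$.

By stationarity, $j \mapsto h_\varphi(\ga \omega_j)$ is a bounded martingale. Suppose $\abs{\ga o} \le r \le 2$, and let $\tau$ be the first time $j$ with $\abs{\ga \omega_j o} > r$. On the event $\tau = +\infty$, the height of $\ga \omega_j o$ tends to zero almost surely, by Theorem~\ref{thm:LLN}. In that case $h_\varphi(\ga \omega_j) \to 0$ for $\varphi \in \mathcal{V}$, by \eqref{eqn:Poisson} and \eqref{eqn:uniform ac}. Optional stopping therefore gives
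\begin{equation} \label{eqn:stopping}
h_\varphi(\ga) = \Eb\big[ h_\varphi(\ga \omega_\tau) \mathbf{1}_{\tau < +\infty} \big] \quad \text{and} \quad \ga_* \nu(A) \ge \Eb\big[ (\ga \omega_\tau)_* \nu(A) \mathbf{1}_{\tau < +\infty} \big]
\end{equation}
for all $\varphi \in \mathcal{V}$ and all Borel sets $A \subset \Fc$.

\begin{lemma} \label{lem:L bound}
There is $r_0 \in (0,1)$ such that $\abs{\Lc \varphi(\xi)} \lesssim [\varphi]_1$ for all $\varphi \in \mathcal{V}$ and $\abs{\xi} \le r_0$.
\end{lemma}

\begin{proof}
By \eqref{eqn:Poisson} and \eqref{eqn:uniform ac}, there is $r_0 < e^{-L}/2$ such that the set $A := \Fc \smallsetminus \{ \abs{\eta} < 2r_0 \}$ satisfies $g_* \nu(A) \ge 1/2$ whenever $\abs{go} > e^{-L}$. Let $\abs{\ga o} < 2r_0$ and apply \eqref{eqn:stopping} with $r = e^{-L}$. Since $x \mapsto \log \abs{x}$ is $1$-Lipschitz on $X$, we have $\abs{\ga \omega_\tau o} \le 1$. Hence
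$$
\abs{h_\varphi(\ga)} \le [\varphi]_1 \Prob(\tau < +\infty) \le 2 [\varphi]_1 \, \ga_* \nu(A).
$$
Lemma~\ref{lem:positivity}, applied to $2[\varphi]_1 \mathbf{1}_A \pm \varphi$, gives $\abs{\Lc\varphi} \le 2 [\varphi]_1 \Lc \mathbf{1}_A$ on $\{ \abs{\xi} \le r_0 \}$. The function $\Lc \mathbf{1}_A$ is bounded on this ball.
\end{proof}

\subsection{Two estimates for the seminorms}

Let $\mathcal{V}_M \subset \mathcal{V}$ consist of the functions equal to $p(\eta / \abs{\eta}^2)$ on $\{ \abs{\eta} \ge 4 \}$, where $p$ is a real polynomial on $\Rb^d$ of degree at most $M$. Note that $\dim \mathcal{V}_M \ge M^d / d!$.

\begin{proposition} \label{prop:lower}
There is $C_0 > 0$ such that $\norm{\varphi}_\infty \le e^{C_0 M} [\varphi]_1$ for all $M \ge 1$ and $\varphi \in \mathcal{V}_M$.
\end{proposition}

\begin{proof}
Assume $\norm{\varphi}_\infty = 1$, so that $\sup_U \abs{p} = 1$ for $U := \{ u \in \Rb^d : \abs{u} \le 1/4 \}$. Below, $C > 1$ denotes constants independent of $M$ and $p$. The substitution $\eta = u / \abs{u}^2$ shows that $\Lc \varphi$ is the restriction to real points of
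$$
\Phi(z) := \int_U \mathcal{K}(z, u) p(u) \, du, \qquad \mathcal{K}(z,u) := \big(1 - 2 z \cdot u + (z \cdot z)(u \cdot u)\big)^{-d},
$$
where $z \cdot u = \sum_j z_j u_j$. The function $\Phi$ is holomorphic and bounded by $C$ on a fixed neighborhood of the closed unit ball of $\Cb^d$.

The Lie ball
$$
\Dc := \{ z \in \Cb^d : \abs{z \cdot z} < 1, \ 1 - 2 \abs{z}^2 + \abs{z \cdot z}^2 > 0 \}
$$
contains $U$, lies in the unit ball, and is invariant under multiplication by complex numbers of modulus one. By Hua \cite[Chapter IV]{Hua}, its Bergman kernel for the normalized volume $dw$ is $\mathcal{K}(z, \bar w)$. So $p(u) = \int_{\Dc} \mathcal{K}(u, \bar w) p(w) \, dw$, and
$$
\int_U p(u)^2 du = \int_{\Dc} p(w) \Phi(\bar w) \, dw = \int_{\Dc} p(w) \Phi_M(\bar w) \, dw.
$$
Here $\Phi_M$ is the Taylor polynomial of $\Phi$ of degree $M$ at $0$; homogeneous polynomials of different degrees are orthogonal on $\Dc$. The classical inequalities of Markov and Bernstein--Walsh for polynomials give $\int_U p^2 \ge C^{-M}$ and $\sup_{\Dc} \abs{p} \le C^M$. Hence $\sup_{\Dc} \abs{\Phi_M} \ge C^{-M}$.

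On the other hand, the two constants theorem, applied in each variable in turn, gives $\rho, \theta \in (0,1)$ depending only on $r_0$ and $d$ such that
$$
\sup_{z \in \Cb^d, \, \abs{z} \le \rho} \abs{\Phi(z)} \le C \sup_{\xi \in \Rb^d, \, \abs{\xi} \le r_0} \abs{\Phi(\xi)}^\theta.
$$
By Cauchy's estimates and Lemma~\ref{lem:L bound}, $\sup_{\Dc} \abs{\Phi_M} \le C^M [\varphi]_1^\theta$. Comparing the two bounds proves the proposition.
\end{proof}

The second estimate combines the discreteness of $\Ga$ with the finiteness of $\supp \msf$. What matters is that the exponent of $N$ is smaller than $d$.

\begin{proposition} \label{prop:contraction}
There is $C_1 > 0$ such that for every $N \in \Nb$ and $r \in [1, 2 - 1/N]$, the inequality
$$
[\varphi]_r \le \tfrac{1}{16} [\varphi]_{r + 1/N}
$$
holds on a subspace of $\mathcal{V}$ of codimension at most $C_1 N^{d - 1/2}$.
\end{proposition}

\begin{proof}
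By \eqref{eqn:Poisson} and \eqref{eqn:uniform ac}, there is $C$ such that for every $g \in \Gsf$, the measure $g_* \nu$ gives mass at least $1/2$ to $\{ \eta : \abs{\eta - go} \le C y(go) \}$. Let $C' := C + e^L$. Let $\epsilon \in (0, 1/(4C'))$ be a constant, to be chosen independently of $N$ and $r$. Set $r' := r + 1/(2N)$ and consider the hyperplane $\Pi := \{ x \in X : \abs{x} = r' \} \cong \Hb^d$. Let
$$
\Sigma := \{ \ga \in \Ga : \dist_X(\ga o, \Pi) \le L \text{ and } y(\ga o) \ge \epsilon/N \}.
$$
The set $\Sigma o$ lies within distance $L$ of $\{ x \in \Pi : y(x) \ge e^{-L} \epsilon / N \}$, which is a ball in $\Pi$ of radius $\log N + O(1)$. This ball is covered by $O(N^{d-1} (1 + \log N))$ unit balls. Since $\Ga$ is discrete, $\# \Sigma \le C_1 N^{d - 1/2}$ with $C_1 = C_1(\epsilon)$. We claim that the inequality holds whenever $h_\varphi$ vanishes on $\Sigma$.

Let $x := \ga o$ satisfy $\abs{x} \le r$, and let $\tau$ be the first time $j$ with $\abs{\ga \omega_j o} > r'$. If $\tau < +\infty$, the exit point $x' := \ga \omega_\tau o$ is within distance $L$ of $\Pi$, and so $r' < \abs{x'} \le r' + e^L y(x')$. Let $\Omega$ be the event that $\tau < +\infty$ and $\ga \omega_\tau \notin \Sigma$. On $\Omega$ we have $y(x') < \epsilon/N$, hence $\abs{x'} \le r + 1/N$. By \eqref{eqn:stopping},
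$$
\abs{h_\varphi(\ga)} \le \Prob(\Omega) \, [\varphi]_{r + 1/N}.
$$
On $\Omega$ we also have $(\ga \omega_\tau)_* \nu(A) \ge 1/2$ for the shell
$$
A := \{ \eta \in \Rb^d : \big| \abs{\eta} - r' \big| \le C' \epsilon / N \}.
$$
So \eqref{eqn:stopping} gives $\Prob(\Omega) \le 2 \ga_* \nu(A)$.

The Euclidean distance $\rho$ from $x$ to $A$ is at least $\max(y(x), 1/(4N))$. For $s \ge \rho$, the set $\{ \eta \in A : \abs{\eta - x} \le s \}$ has Euclidean volume $\lesssim \epsilon s^{d-1} / N$. By \eqref{eqn:Poisson},
$$
\ga_* \Leb(A) \lesssim \rho^d \sum_{j \ge 0} (2^j \rho)^{-2d} \, \frac{\epsilon (2^j \rho)^{d-1}}{N} \lesssim \frac{\epsilon}{N \rho} \le 4\epsilon,
$$
with constants independent of $\epsilon$, $N$, $r$, and $\ga$. By \eqref{eqn:uniform ac}, we can choose $\epsilon$ so that $\ga_* \nu(A) \le 1/32$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyperbolic}}

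We use the Rogers--Shephard inequality \cite{RS}. It states that if $\mathcal{C}$ is a symmetric convex body in a $k$-dimensional Euclidean space and $E$ is a subspace, then
\begin{equation} \label{eqn:RS}
\Vol(\mathcal{C}) \le \Vol(\mathcal{C} \cap E) \Vol(\operatorname{pr}_{E^\perp} \mathcal{C}) \le \binom{k}{\dim E} \Vol(\mathcal{C}).
\end{equation}

Given $N \in \Nb$, let $M \ge 1$ be the least integer with $k := \dim \mathcal{V}_M \ge 2 C_1 N^{d - 1/2}$. Then
\begin{equation} \label{eqn:M small}
M \lesssim N^{1 - 1/(2d)}.
\end{equation}
Fix a Euclidean structure on $\mathcal{V}_M$. By Proposition~\ref{prop:lower}, each $[\,\cdot\,]_{1 + j/N}$ with $0 \le j \le N$ is a norm on $\mathcal{V}_M$. Let $\mathcal{C}_j$ be its unit ball, so that $\mathcal{C}_0 \supset \dots \supset \mathcal{C}_N$.

By Proposition~\ref{prop:contraction}, for each $j < N$ there is a subspace $E \subset \mathcal{V}_M$ of dimension at least $k/2$ with $\mathcal{C}_j \cap E \supset 16 (\mathcal{C}_{j+1} \cap E)$. So \eqref{eqn:RS} gives
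$$
\Vol(\mathcal{C}_j) \ge 2^{-k} \, 16^{k/2} \Vol(\mathcal{C}_{j+1}) = 2^k \Vol(\mathcal{C}_{j+1}),
$$
and hence $\Vol(\mathcal{C}_0) \ge 2^{Nk} \Vol(\mathcal{C}_N)$. On the other hand, $[\varphi]_2 \le \norm{\varphi}_\infty \le e^{C_0 M} [\varphi]_1$ on $\mathcal{V}_M$, so $\Vol(\mathcal{C}_0) \le e^{C_0 M k} \Vol(\mathcal{C}_N)$. Therefore $N \log 2 \le C_0 M$. For large $N$ this contradicts \eqref{eqn:M small}. \qed

\end{document}
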